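\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\crs}{\mathrm{cr}}
\newcommand{\ocr}{\mathrm{ocr}}
\newcommand{\pcr}{\mathrm{pcr}}

\begin{document}

\title{Crossing number of graphs is almost linear\\ in the odd crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{crossing number} $\crs(G)$ of a graph $G$ is the smallest number of crossings in a drawing of $G$ in the plane. The \emph{odd crossing number} $\ocr(G)$ is the smallest number of pairs of edges that cross an odd number of times in such a drawing. By the Hanani--Tutte theorem, the two numbers vanish together.

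In 2000, Pach and T\'oth proved that $\crs(G)\le 2\,\ocr(G)^2$. We lower the exponent to $1+o(1)$: if $k=\ocr(G)\ge 3$, then $\crs(G)\le k\cdot\exp\bigl(O(\sqrt{\log k\log\log k})\bigr)$. The same bound follows for the pair crossing number, where the best known exponent was $3/2$. Both results hold on every fixed surface.

The proof works with the symmetric matrix over $\Z_2$ that records the parities of crossings. We find a spanning tree whose contraction keeps this matrix sparse.
\end{abstract}

\section{Introduction}

The \emph{crossing number} $\crs_S(G)$ of a graph $G$ on a surface $S$ is the smallest number of crossings in a drawing of $G$ on $S$. Two distinct edges form an \emph{odd pair} in a drawing if they cross an odd number of times. The \emph{odd crossing number} $\ocr_S(G)$ is the smallest number of odd pairs in a drawing of $G$ on $S$. The \emph{pair crossing number} $\pcr_S(G)$ is the smallest number of pairs of edges that cross at least once. We omit $S$ for the sphere, or equivalently the plane. The definitions give $\ocr_S(G)\le\pcr_S(G)\le\crs_S(G)$.

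The interest in odd pairs comes from the Hanani--Tutte theorem~\cite{Ha34,Tu70}, by which a graph is planar if it has a drawing in the plane with no odd pair of nonadjacent edges. Its weak form, where all odd pairs are forbidden, holds on every surface~\cite{CN00,PSS09}. It is natural to ask for a quantitative version: if the matrix of crossing parities is close to zero, must the graph be close to planar? Fulek and Kyn\v{c}l~\cite{FK19} measured the matrix by its rank, and showed that the resulting minimum rank problem computes the $\Z_2$-genus. We measure the matrix by the number of its nonzero entries, and compare this number with the crossing number.

Pach and T\'oth~\cite{PT00} asked whether the three crossing numbers coincide in the plane, and proved that $\crs(G)\le 2\,\ocr(G)^2$. Pelsmajer, Schaefer and \v{S}tefankovi\v{c} extended this inequality to all surfaces~\cite{PSS09}. They also found graphs for which $\ocr$ is smaller than $\pcr$ by a constant factor~\cite{PSS08}; see also T\'oth~\cite{To08}. To our knowledge, no larger gap is known, and no subquadratic upper bound on $\crs$ in terms of $\ocr$ has been proved. Schaefer's survey~\cite{Sch} gives a detailed account.

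More is known for $k=\pcr(G)$. Valtr~\cite{Va05} and T\'oth~\cite{To08} saved logarithmic factors in the quadratic bound. Using separators in string graphs, T\'oth~\cite{To13} reduced the exponent to $7/4+o(1)$ and Matou\v{s}ek~\cite{Ma14} to $3/2+o(1)$. After an improvement by Karl and T\'oth~\cite{KT21}, Sol\'e Pi~\cite{So25} obtained $\crs(G)=O(k^{3/2})$, the best bound we are aware of. Kolman and Matou\v{s}ek~\cite{KM04} proved that $\crs(G)=O\bigl(\log^3 n\cdot(k+\sum_v\deg(v)^2)\bigr)$ for graphs with $n$ vertices. This is close to linear only when $k$ is not much smaller than the sum of the squared degrees.

We determine the correct exponent for all graphs.

\begin{theorem}\label{thm:main}
For every surface $S$ there is a constant $C$ such that every graph $G$ with $k=\ocr_S(G)\ge 3$ satisfies
\[
\crs_S(G)\le k\cdot\exp\bigl(C\sqrt{\ln k\,\ln\ln k}\bigr).
\]
Moreover, the bound is achieved by a drawing in which every component of $G$ has a spanning tree whose edges are not crossed.
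\end{theorem}

Since the right-hand side increases with $k$, we get the following.

\begin{corollary}\label{cor:pair}
On every fixed surface $S$,
\[
\ocr_S(G)\le \pcr_S(G)\le\crs_S(G)\le\ocr_S(G)^{1+o(1)}\le\pcr_S(G)^{1+o(1)}.
\]
\end{corollary}

Theorem~\ref{thm:main} does not give a linear bound, and it counts odd pairs of adjacent edges too. We return to both points in Section~\ref{sec:conclusion}.

For a graph with a single vertex in the plane, the parities of crossings determine which loops have to cross. We therefore contract a spanning tree. This replaces every edge by its fundamental cycle, so one odd pair of tree edges can create many odd pairs. The main point of the proof is that this interaction of the tree with itself can be kept small, for a suitable random tree.

Several ingredients are borrowed. Contraction of edges in drawings is the technique of Pelsmajer, Schaefer and \v{S}tefankovi\v{c}~\cite{PSS07,PSS09}. Building a tree by rounds of cluster contractions goes back to Alon, Karp, Peleg and West~\cite{AKPW}, and our clusters are the boundary-linked expanders of Goranci, R\"acke, Saranurak and Tan~\cite{GRST}. Sampling a nonplanar graph from a flow appears in~\cite{KM04,BLR10,Ma14}. The approximation algorithm of Chuzhoy and Tan~\cite{CT22} uses a dichotomy between clusters with many crossings and clusters with random routings of small mean square congestion. Lemma~\ref{lem:root} is a dichotomy of this kind for odd pairs, which we derive from a theorem of R\"acke~\cite{Ra08}. The way we expose two branches of a random tree is the one in Wilson's algorithm~\cite{Wi96}.

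\paragraph*{Organization.}
Sections~\ref{sec:graphs} and~\ref{sec:tools} contain definitions and tools. Section~\ref{sec:lowrank} treats graphs with one vertex; it is needed only for surfaces other than the sphere. In Section~\ref{sec:trees} we construct the random trees, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} lists open problems.

\section{Graphs on surfaces}\label{sec:graphs}

For background on surfaces see~\cite{MT01}. A \emph{surface} is a compact connected $2$-manifold without boundary. For a surface $S$ of Euler genus $g$, the space $H_1(S;\Z_2)$ has dimension $g$. It carries the \emph{intersection form} $x\cdot y$, which is the parity of the number of crossings of two closed curves in general position representing $x$ and $y$. By the classification of surfaces, every nondegenerate symmetric bilinear form over $\Z_2$ is the intersection form of exactly one surface, and orthogonal sums correspond to connected sums.

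Graphs are finite and may have loops and parallel edges. An edge that is not a loop is a \emph{link}. For a set $X$ of vertices, $\delta(X)$ is the set of links with exactly one end in $X$. For a function $b$ on the vertices we write $b(X)=\sum_{v\in X}b(v)$.

In a \emph{drawing}, vertices are distinct points and edges are simple curves, closed in the case of loops, with no vertex in their interior. Interiors of edges meet in finitely many points, and each of these is a proper crossing of exactly two edges. The \emph{rotation} at a vertex is the cyclic order of the ends of edges around it, taken up to reversal. If a construction makes an edge cross itself, we reconnect the four branches at that point so that the edge remains a single curve. This changes neither the rotations nor the crossings with other edges.

A drawing is \emph{independently even} if no odd pair consists of two nonadjacent edges. Fulek and Kyn\v{c}l proved that an independently even drawing of $K_{3,t}$ requires Euler genus at least $(t-2)/2$. We use this in the following form.

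\begin{lemma}[\cite{FK18}; {\cite[Theorem 1]{FK19}}]\label{lem:K3t}
The graph $K_{3,2g+3}$ has no independently even drawing on a surface of Euler genus $g$.
\end{lemma}

\section{Topological and algebraic tools}\label{sec:tools}

\subsection{The crossing matrix and contractions}

The \emph{crossing matrix} $A=A_\D$ of a drawing $\D$ of $G$ has $A(a,b)=1$ if the edges $a,b$ form an odd pair, and $A(a,b)=0$ otherwise. We identify sets of edges with vectors over $\Z_2$ and extend $A$ to a bilinear form. Since $A$ is symmetric with zero diagonal,
\begin{equation}\label{eq:alt}
A(X,X)=0\quad\text{for every set $X$ of edges.}
\end{equation}
In inequalities, the values of $A$ are read as the integers $0$ and $1$.

A \emph{rooted forest} $F$ in $G$ is a forest containing all vertices of $G$, with one root in each component. Let $P_v$ be the edge set of the path in $F$ from $v$ to the root of its component. For an edge $a=uv$ outside $F$ put
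\[
\hat a=\{a\}+P_u+P_v .
\]
In particular, $\hat a=\{a\}$ if $a$ is a loop. The next lemma records the effect of the contractions used in~\cite{PSS07,PSS09}.

\begin{lemma}\label{lem:contract}
Let $\D$ be a drawing of $G$ on $S$ and let $F$ be a rooted forest in $G$. Then $G/F$ has a drawing $\D/F$ on $S$ with the following properties.
\begin{enumerate}[{\rm 1)}]
\item $A_{\D/F}(a,b)=A_\D(\hat a,\hat b)$ for all edges $a,b$ outside $F$.
\item Every drawing of $G/F$ on $S$ with the rotations of $\D/F$ can be turned into a drawing of $G$ with the rotations of $\D$, with the same crossings, and with no crossing on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a leaf of $F$ that is not a root, and let $e=uv$ be its edge in $F$. Move $v$ along $e$ until it merges with $u$, and extend the other ends at $v$ by curves running side by side along $e$. The extensions do not cross each other. Each of them crosses an edge $b$ once for every crossing of $b$ with $e$. So if $n_a$ is the number of ends of $a$ at $v$, then the new crossing parity of distinct edges $a,b$ is
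\[
A(a,b)+n_aA(e,b)+n_bA(a,e)=A(a+n_ae,\;b+n_be).
\]
We repeat this until $F$ is contracted. An end that starts at $v$ is extended along exactly the edges of $P_v$, which gives~1).

After one step, the ends that came from $v$ are consecutive in the rotation at the merged vertex. In any drawing with this rotation we can split them off again by a short uncrossed edge. This gives~2).
\end{proof}

\subsection{Flows with values in a normed space}

Let $H$ be a connected graph without loops, with an arbitrary orientation of its edges. A \emph{flow} with values in a real vector space $B$ is a map $\varphi\colon E(H)\to B$. Its \emph{divergence} at $v$ is the sum of $\varphi$ over the edges leaving $v$ minus the sum over the edges entering $v$.

A \emph{decomposition tree} for $H$ is a rooted tree whose leaves are the vertices of $H$, together with the following data. Every node is mapped to a vertex of $H$, each leaf to itself. Every tree edge $t$ is mapped to a path $\pi_t$ in $H$ between the images of its two nodes. Let $X_t$ be the set of leaves below $t$.

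\begin{theorem}[R\"acke~\cite{Ra08}]\label{thm:racke}
There is a function $R(n)=O(\log n)$, with $R(n)\ge 1$, such that every connected graph $H$ without loops and with at most $n$ vertices has a random decomposition tree satisfying
\[
\E\sum_{t:\,e\in\pi_t}|\delta(X_t)|\le R(n)\quad\text{for every edge $e$ of $H$.}
\]
\end{theorem}

R\"acke states the theorem for graphs with capacities. For parallel edges, take their number as the capacity and let each path use a random one of them.

\begin{corollary}\label{cor:flow}
Let $H$ be as in Theorem~\ref{thm:racke}, let $B$ be a normed space, and let $b\colon V(H)\to B$. Suppose that $b(V(H))=0$ and $\|b(X)\|\le\beta|\delta(X)|$ for all $X\subseteq V(H)$. Then there is a flow $\varphi$ with divergence $b$ such that $\|\varphi(e)\|\le\beta R(n)$ for every edge $e$.
\end{corollary}

\begin{proof}
Given a decomposition tree, send the vector $b(X_t)$ along $\pi_t$, from the image of the lower node of $t$ to the image of the upper node. The contributions at inner nodes cancel, so the sum over all $t$ is a flow with divergence $b$. Its norm on $e$ is at most $\beta\sum_{t:\,e\in\pi_t}|\delta(X_t)|$. Let $\varphi$ be the expectation of this flow.
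\end{proof}

\section{Low-rank matrices and graphs with one vertex}\label{sec:lowrank}

The goal of this section is a linear bound for graphs with one vertex.

\begin{proposition}\label{prop:onevertex}
For every $g\ge 0$ there is a constant $c_g$ with the following property. If a graph with one vertex has a drawing with $k$ odd pairs on a surface $S$ of Euler genus $g$, then it has a drawing on $S$ with the same rotation and at most $c_gk$ crossings.
\end{proposition}

We write the rotation as a cyclic word $W$ in which every loop occurs twice, and speak of drawings of $W$. Let $I(a,b)=1$ if the distinct loops $a,b$ alternate in $W$, and $I(a,b)=0$ otherwise. If we cut $W$ into a linear word, then $I(a,b)$ is the parity of the number of pairs in which an end of $a$ precedes an end of $b$.

Every word has a drawing in a disc in which alternating loops cross once and other loops do not cross. Indeed, draw the loops as chords of the complement of a small disc around the vertex on the sphere. This proves the proposition for $g=0$, since on the sphere the alternating pairs are exactly the odd pairs.

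\subsection{Pivoting}

The following operations on words are well known from the theory of circle graphs; see~\cite{Bo94}.

\begin{lemma}\label{lem:pivot}
Let $S'$ be a surface.
\begin{enumerate}[{\rm 1)}]
\item Let $W=qW_1qW_2$, and let $W'$ be $W_1W_2$ with $W_1$ reversed. A drawing of $W'$ on $S'$ gives a drawing of $W$ with the same crossings on $S'$ with a crosscap added. The matrix of $W'$ is
\[I'(a,b)=I(a,b)+I(a,q)I(b,q).\]
\item Let $W=qW_1pW_2qW_3pW_4$ and $W'=W_3W_2W_1W_4$. A drawing of $W'$ on $S'$ gives a drawing of $W$ with the same crossings on $S'$ with a handle added. The matrix of $W'$ is
\[I'(a,b)=I(a,b)+I(a,q)I(b,p)+I(a,p)I(b,q).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a disc around the vertex of $W$. In 1) attach a twisted band along $q$, and in 2) attach untwisted bands along $p$ and $q$. We get a M\"obius strip or a torus with a hole, and its boundary meets the remaining ends in the cyclic order $W'$. Substitute this surface for a small disc around the vertex in the drawing of $W'$.

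For an end $x$ and $s\in\{p,q\}$, let $\sigma_s(x)=1$ if $x$ lies between the two letters $s$ in the displayed word $W$, and $\sigma_s(x)=0$ otherwise. The sum of $\sigma_s$ over the two ends of $a$ is $I(a,s)$. In 1), two ends $x,x'$ change their order exactly when $\sigma_q(x)\sigma_q(x')=1$. In 2), they do so exactly when $\sigma_q(x)\sigma_p(x')+\sigma_p(x)\sigma_q(x')=1$ in $\Z_2$. Summing over the ends of $a$ and $b$ gives the formulas.
\end{proof}

\subsection{Choosing the pivots}

Consider a drawing of $W$ on $S$ and let $y_a\in H_1(S;\Z_2)$ be the class of the loop $a$. Two loops cross at the vertex exactly when they alternate. Hence $y_a\cdot y_b=I(a,b)+A(a,b)$ for $a\ne b$. So $I$ differs from a matrix of rank at most $g$ only on the diagonal and at the odd pairs, and Proposition~\ref{prop:onevertex} follows from the next lemma. We choose the pivots as typical columns, in the spirit of column subset selection for binary matrices~\cite{DHJWZ}.

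\begin{lemma}\label{lem:lowrank}
Let $S$ have Euler genus $g$, and let a vector $y_a\in H_1(S;\Z_2)$ be given for every loop $a$ of $W$. Put $N(a,b)=y_a\cdot y_b$, and call a pair of distinct loops \emph{bad} if $I(a,b)\ne N(a,b)$. If there are at most $k$ bad pairs, then $W$ has a drawing on $S$ with at most $c_gk$ crossings, where $c_g$ depends only on $g$.
\end{lemma}

\begin{proof}
We use induction on $g$, with $c_0=1$ and $c_g=\max\{1+8\cdot4^g,\,2^{g+6}c_{g-1}\}$. The case $g=0$ was settled above, so let $g\ge1$.

Let $n(u)$ be the number of loops $a$ with $y_a=u$. Choose $u,v$ with $u\cdot v=1$, possibly equal, so that $M=n(u)n(v)$ is largest, and name them so that $n(u)\ge n(v)$. If $M\le 8k$, then at most $k+4^gM\le c_gk$ pairs alternate, and we draw $W$ in a disc. Assume that $M>8k$.

Let $d(a)$ be the number of bad pairs containing $a$, so that $\sum_a d(a)\le 2k$. Choose independent uniformly random loops $q$ and $p$ with $y_q=u$ and $y_p=v$. Each of the inequalities
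\begin{equation}\label{eq:d}
d(q)\le 8k/n(u),\qquad d(p)\le 8k/n(v)
\end{equation}
fails with probability at most $1/4$. If $u\ne v$, then the pair $\{p,q\}$ is bad with probability at most $k/M<1/8$. Fix a choice for which none of these three events occurs. There are three cases.
\begin{enumerate}[(a)]
\item $u\cdot u=1$. We apply Lemma~\ref{lem:pivot}, part 1), to $q$. Let $Y$ be the span of $u$, and let $(s,t)=(1,0)$.
\item $u\cdot u=0$ and $v\cdot v=0$. Then $u\ne v$, so $I(p,q)=1$. We apply part 2) to $p$ and $q$. Let $Y$ be the span of $u,v$, and let $(s,t)=(0,1)$.
\item $u\cdot u=0$ and $v\cdot v=1$. Again $I(p,q)=1$. We apply part 1) to $p$ and then to $q$. Let $Y$ be the span of $u,v$, and let $(s,t)=(1,1)$.
\end{enumerate}
In each case the matrix of the resulting word $W'$ is
\begin{equation}\label{eq:schur}
I'(a,b)=I(a,b)+s\,I(a,q)I(b,q)+t\bigl(I(a,q)I(b,p)+I(a,p)I(b,q)\bigr).
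\end{equation}
In case (c) this holds because the first step replaces $I(a,q)$ by $I(a,q)+I(a,p)$.

The form on $Y$ is nondegenerate. It is the form of the projective plane, the torus and the Klein bottle in the respective cases. Let $S'$ be the surface whose intersection form is the restriction to $Y^\perp$. Then $S$ arises from $S'$ by adding a crosscap, a handle or two crosscaps, respectively. So a drawing of $W'$ on $S'$ gives a drawing of $W$ on $S$ with the same crossings.

Let $y'_a$ be the orthogonal projection of $y_a$ to $Y^\perp$. The inverse of the Gram matrix of the chosen basis of $Y$ is $(1)$ in case (a), and $\left(\begin{smallmatrix}s&1\\1&0\end{smallmatrix}\right)$ otherwise. Hence $N'(a,b)=y'_a\cdot y'_b$ is given by~\eqref{eq:schur} with $N$ in place of $I$.

It remains to count the pairs with $I'(a,b)\ne N'(a,b)$. By the maximality of $M$, at most $2^gn(v)$ loops satisfy $N(a,q)=1$, and at most $2^gn(u)$ loops satisfy $N(a,p)=1$. By~\eqref{eq:d}, the number of ordered pairs with $I(a,q)I(b,p)\ne N(a,q)N(b,p)$ is at most
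\[
d(q)2^gn(u)+d(p)2^gn(v)+d(p)d(q)\le 16\cdot2^gk+64k^2/M\le(16\cdot 2^g+8)k .
\]
Since $n(v)\le n(u)$, the number of ordered pairs with $I(a,q)I(b,q)\ne N(a,q)N(b,q)$ is at most
\[
2d(q)2^gn(v)+d(q)^2\le(16\cdot 2^g+8)k .
\]
So $W'$ has at most $(32\cdot2^g+17)k\le2^{g+6}k$ bad pairs. The induction hypothesis for $S'$ finishes the proof.
\end{proof}

\section{Random spanning trees of expanders}\label{sec:trees}

Let $H$ be a connected graph without loops, and let $\mu$ be a positive function on $V=V(H)$. For $0<\alpha\le1$, we call $(H,\mu)$ an \emph{$\alpha$-expander} if
\[
|\delta(X)|\ge\alpha\min\{\mu(X),\mu(V\setminus X)\}\quad\text{for all }X\subseteq V.
\]
Given a rooted spanning tree of $H$, the \emph{load} of an edge $e$ is
\[
\lambda(e)=\sum_{v:\,e\in P_v}\mu(v).
\]
Throughout this section, $(H,\mu)$ is an $\alpha$-expander with at most $n$ vertices. It is drawn on a surface $S$ of Euler genus $g$, with crossing matrix $A$ and with $k$ odd pairs. We put
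\begin{equation}\label{eq:Q}
h=3(2g+3)(2g+2),\qquad R=R(n),\qquad Q=8\sqrt h\,R^2/\alpha .
\end{equation}
The number $h$ counts the pairs of nonadjacent edges of $K_{3,2g+3}$.

\begin{proposition}\label{prop:tree}
The graph $H$ has a random rooted spanning tree such that $\E\,\lambda(e)\le Q$ for every edge $e$, and
\[
\E\sum_{u,v\in V}\mu(u)\mu(v)A(P_u,P_v)\le 4Q^2k .
\]
\end{proposition}

We first choose a random root together with a flow into it, and then round the flow to a tree.

\subsection{Choosing the root}

Let $z=\mu(V)$. A \emph{flow to $r$} is a real flow with divergence $\mu(v)$ at every vertex $v\ne r$.

\begin{lemma}\label{lem:root}
There is a random vertex $r$, with a flow $\varphi_r$ to $r$ for each of its values, such that one of the following holds.
\begin{enumerate}[{\rm 1)}]
\item $z^2\le4Q^2k$, and $\E|\varphi_r(e)|\le Q$ for every edge $e$.
\item $\E\,\varphi_r(e)^2\le Q^2$ for every edge $e$.
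\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=2R/\alpha$, so that $Q=4\sqrt h\,\eta R$. The first claim is the theorem of Leighton and Rao~\cite{LR99} in the form we need.

\begin{claim}\label{cl:path}
There is a random path $\Gamma$ in $H$ whose first and last vertices are independent, each with distribution $\mu/z$, and such that $\Pr[e\in\Gamma]\le\eta/z$ for every edge $e$.
\end{claim}

\begin{proof}
Consider $\R^{V\times V}$ with the $\ell_1$-norm. Let the coordinate $(s,t)$ of $b(v)$ be
\[
\frac{\mu(s)\mu(t)}{z^2}\,(\mathbf 1_{v=s}-\mathbf 1_{v=t}).
\]
Then $\|b(X)\|=2\mu(X)\mu(V\setminus X)/z^2\le 2|\delta(X)|/(\alpha z)$. Corollary~\ref{cor:flow} gives $s$--$t$ flows of value $\mu(s)\mu(t)/z^2$, whose absolute values sum to at most $\eta/z$ on each edge. Decompose them into paths and cycles, and discard the cycles. For $s=t$ use the path with no edges. The weights of all the paths form the distribution of $\Gamma$.
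\end{proof}

\begin{claim}\label{cl:meet}
Let $\Gamma,\Gamma'$ be independent copies of this path. Then
\[
\Pr[\Gamma\text{ and }\Gamma'\text{ share a vertex}]+2k\eta^2/z^2\ge 1/h .
\]
\end{claim}

\begin{proof}
Map the vertices of $K_{3,2g+3}$ independently to $V$, each with distribution $\mu/z$. Orient the edges of $K_{3,2g+3}$ arbitrarily. Map each of them, independently, to a path distributed as $\Gamma$ conditioned on the prescribed first and last vertex. The images of two nonadjacent edges are then independent copies of $\Gamma$.

Suppose that for all $h$ pairs of nonadjacent edges, the two paths share no vertex and no edge of one forms an odd pair with an edge of the other. Then the corresponding curves on $S$ meet only in proper crossings, and in an even number of them. A small generic perturbation of all the curves preserves these parities. After removing self-crossings we have an independently even drawing of $K_{3,2g+3}$ on $S$, contrary to Lemma~\ref{lem:K3t}.

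Hence, with probability at least $1/h$, the paths $\Gamma$ and $\Gamma'$ share a vertex or contain edges $e\in\Gamma$ and $f\in\Gamma'$ with $A(e,f)=1$. By Claim~\ref{cl:path}, the latter event has probability at most $2k(\eta/z)^2$.
\end{proof}

Let $\nu$ be a probability distribution on $V$, to be chosen below; it will be the distribution of $r$. For $v\in V$ define a function $b(v)$ on the support of $\nu$ by
\[
b(v)(r)=\mu(v)-z\mathbf 1_{v=r}.
\]
We have $b(V)=0$. A flow with divergence $b$ is a family of real flows $\varphi_r$, where $\varphi_r$ is a flow to $r$. Since $b(V\setminus X)=-b(X)$, it suffices to check the assumption of Corollary~\ref{cor:flow} for sets $X$ with $\mu(X)\le z/2$. Such sets satisfy $\mu(X)\le|\delta(X)|/\alpha\le\eta|\delta(X)|$.

Suppose first that $z^2\le4h\eta^2k$. Then $z^2\le 4Q^2k$. Take $\nu=\mu/z$ and the norm of $L^1(\nu)$. We have
\[
\|b(X)\|\le\mu(X)+z\nu(X)=2\mu(X)\le2|\delta(X)|/\alpha .
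\]
Corollary~\ref{cor:flow} gives $\E|\varphi_r(e)|\le 2R/\alpha\le Q$, so 1) holds.

Now suppose that $z^2>4h\eta^2k$. By Claim~\ref{cl:meet}, the paths $\Gamma$ and $\Gamma'$ share a vertex with probability at least $1/(2h)$. Conditioned on this event, let $\nu$ be the distribution of the first vertex of $\Gamma$ that lies on $\Gamma'$. This vertex can be in $X$ only if both paths visit $X$, so
\[
\nu(X)\le 2h\Pr[\Gamma\text{ visits }X]^2 .
\]
A path that visits $X$ starts in $X$ or uses an edge of $\delta(X)$. Hence
\[
\Pr[\Gamma\text{ visits }X]\le\frac{\mu(X)+\eta|\delta(X)|}{z}\le\frac{2\eta|\delta(X)|}{z}.
\]
In the norm of $L^2(\nu)$ we therefore have
\[
\|b(X)\|\le\mu(X)+z\sqrt{\nu(X)}\le\bigl(1+2\sqrt{2h}\bigr)\eta|\delta(X)|\le4\sqrt h\,\eta|\delta(X)| .
\]
Corollary~\ref{cor:flow} gives $(\E\,\varphi_r(e)^2)^{1/2}\le4\sqrt h\,\eta R=Q$, so 2) holds.
\end{proof}

\subsection{From flows to trees}

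The paths $P_u$ and $P_v$ in a random tree are far from independent, since they coincide after they meet. The next lemma shows that their common part does no harm, thanks to~\eqref{eq:alt}.

\begin{lemma}\label{lem:round}
Let $\varphi$ be a flow to a vertex $r$. There is a random spanning tree of $H$ with root $r$ such that $\E\,\lambda(e)\le|\varphi(e)|$ for every edge $e$, and
\[
\E\sum_{u,v\in V}\mu(u)\mu(v)A(P_u,P_v)\le2\sum_{e,f\in E(H)}A(e,f)\,|\varphi(e)|\,|\varphi(f)| .
\]
\end{lemma}

\begin{proof}
Orient the edges so that $\varphi\ge0$. By subtracting flows along directed cycles, which only decreases $\varphi$, we may assume that the edges with $\varphi(e)>0$ form an acyclic digraph. Let $o(v)$ be the total flow on the edges leaving $v$. For $v\ne r$ we have $o(v)\ge\mu(v)>0$. So $r$ is the only possible sink of the digraph, and every maximal directed path ends at $r$.

Let every vertex $v\ne r$ choose one outgoing edge independently, choosing $e$ with probability $\varphi(e)/o(v)$. The chosen edges form a spanning tree with root $r$. Put $p_v(e)=\Pr[e\in P_v]$.

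Let $m(u)$ be the expected total weight $\mu$ of the vertices $v$ whose path $P_v$ visits $u$, including $v=u$. Whether a path reaches a vertex does not depend on the choice made at that vertex. Hence
\[
m(u)=\mu(u)+\sum_{e\text{ from }u'\text{ to }u}m(u')\frac{\varphi(e)}{o(u')} .
\]
By induction along the acyclic digraph, $m(u)=o(u)$ for all $u\ne r$. It follows that
\begin{equation}\label{eq:load}
\E\,\lambda(e)=\sum_v\mu(v)p_v(e)=\varphi(e).
\end{equation}

\begin{claim}\label{cl:indep}
For all vertices $u,v$ and edges $e,f$ we have
\[
\Pr[e\in P_u\setminus P_v\text{ and }f\in P_v]\le p_u(e)p_v(f).
\]
\end{claim}

\begin{proof}
Condition on the path $P_v$. This fixes the choices at its vertices and leaves the other choices unaffected. If $e\in P_u\setminus P_v$, then $P_u$ visits no vertex of $P_v$ before it traverses $e$. So the conditional probability of this event is a sum over those directed paths from $u$ that end with $e$ and avoid $P_v$ before their last vertex. Each term is the product of the probabilities of the edges of the path. The same sum over all directed paths from $u$ ending with $e$ equals $p_u(e)$. Averaging over the paths $P_v$ that contain $f$ proves the claim.
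\end{proof}

Let $J=P_u\cap P_v$. By~\eqref{eq:alt} we have $A(J,J)=0$, and so in $\Z_2$,
\[
A(P_u,P_v)=A(P_u\setminus P_v,\,P_v)+A(J,\,P_v\setminus P_u).
\]
Thus $A(P_u,P_v)=1$ implies that there are edges $e,f$ with $A(e,f)=1$ such that either $e\in P_u\setminus P_v$ and $f\in P_v$, or $e\in P_v\setminus P_u$ and $f\in P_u$. By Claim~\ref{cl:indep},
\[
\E\,A(P_u,P_v)\le\sum_{e,f}A(e,f)\bigl(p_u(e)p_v(f)+p_v(e)p_u(f)\bigr).
\]
Multiply by $\mu(u)\mu(v)$, sum over $u$ and $v$, and use~\eqref{eq:load}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Choose $r$ by Lemma~\ref{lem:root}, and then choose the tree by Lemma~\ref{lem:round} applied to $\varphi_r$. In both alternatives of Lemma~\ref{lem:root} we have $\E\,\lambda(e)\le\E|\varphi_r(e)|\le Q$.

In alternative 1), the sum $\sum_{u,v}\mu(u)\mu(v)A(P_u,P_v)$ is always at most $z^2\le4Q^2k$. In alternative 2), the Cauchy--Schwarz inequality gives $\E|\varphi_r(e)\varphi_r(f)|\le Q^2$. There are $2k$ ordered pairs with $A(e,f)=1$, so the expectation of the sum is at most $4Q^2k$ by Lemma~\ref{lem:round}.
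\end{proof}

\section{Estimating the crossing number}\label{sec:proof}

We contract the graph in rounds. In this section $0<\varepsilon\le1$, $n\ge 2$ is an integer, and $\Lambda\ge1+\ln(2n/\varepsilon)$. We put $\alpha=1/(8\Lambda)$ and define $Q$ by~\eqref{eq:Q}.

\subsection{Decomposition into expanders}

Given a partition of the vertices of a graph into \emph{clusters}, a link is \emph{outer} if it joins two different clusters, and \emph{inner} otherwise. Define
\begin{equation}\label{eq:mu}
\mu(v)=\#\{\text{outer links at }v\}+\varepsilon\cdot\#\{\text{inner links at }v\}.
\end{equation}
For a cluster $U$, let $H_U$ be the graph formed by $U$ and its inner links. The next lemma is a version of the decomposition in~\cite{GRST}; we include the short proof.

\begin{lemma}\label{lem:decomp}
Every graph with $m$ links, $1\le m<n$, has a partition into clusters with at most $\varepsilon\Lambda m$ outer links such that $(H_U,\mu)$ is an $\alpha$-expander for every cluster $U$ with at least two vertices.
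\end{lemma}

\begin{proof}
Vertices incident with no link form singleton clusters, and we ignore them. Start with all other vertices in one cluster. Every cluster $U$ will satisfy $\varepsilon\le\mu(U)\le2m$, so the number $\ell(U)=1+\ln(\mu(U)/\varepsilon)$ lies between $1$ and $\Lambda$. Let
\[
\Psi=\sum_U\mu(U)\ell(U).
\]
Initially $\Psi\le2\varepsilon m\Lambda$.

Suppose that a cluster $U$ splits into nonempty sets $X,X'$ with $s=\mu(X)\le s'=\mu(X')$ that are joined by $c<\alpha s$ links. Replace $U$ by $X$ and $X'$, and update $\mu$. The new weight of $X$ is at most $s+c\le\frac34(s+s')$, and the new weight of $X'$ is at most $s'+c\le s+s'$. Hence $\ell(X)\le\ell(U)-\ln\frac43$ and $\ell(X')\le\ell(U)$. The other clusters are unaffected, so the change of $\Psi$ is at most
\[
-s\ln\tfrac43+2c\Lambda\le s\bigl(\tfrac14-\ln\tfrac43\bigr)<0 .
\]
We repeat this as long as possible. At the end every cluster satisfies the cut condition. Since $\mu$ is positive, each $H_U$ is also connected. Every outer link contributes $2$ to $\sum_U\mu(U)\le\Psi\le2\varepsilon m\Lambda$, which gives the bound on their number.
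\end{proof}

\subsection{One round of contractions}

Give every link weight $w(a)=1$ and every loop weight $w(a)=\varepsilon$. For a drawing $\D$ with crossing matrix $A$, let
\[
\Phi(\D)=\sum_{a,b}w(a)w(b)A(a,b),
\]
where the sum is over ordered pairs of edges. An edge turns into a loop only once. With these weights we pay for the small value of $\varepsilon$ only once, at the very end, and not in every round.

\begin{lemma}\label{lem:oneround}
Let $\D$ be a drawing on $S$ of a graph $G$ with $m$ links, $1\le m<n$. There is a rooted forest $F$ in $G$ such that $G/F$ has at most $\varepsilon\Lambda m$ links and $\Phi(\D/F)\le5Q^2\,\Phi(\D)$.
\end{lemma}

\begin{proof}
Take the partition from Lemma~\ref{lem:decomp}. Every graph $H_U$ is connected, so it has at most $m+1\le n$ vertices. Let $k_U$ be the number of odd pairs in the drawing of $H_U$ contained in $\D$. For each cluster with at least two vertices, choose a rooted spanning tree of $H_U$ by Proposition~\ref{prop:tree}, independently for different clusters. Together with the singleton clusters, these trees form $F$. The links of $G/F$ are the outer links of $G$, so there are at most $\varepsilon\Lambda m$ of them.

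Let $w'$ denote the weights in $G/F$. We have $w'(a)\le w(a)$ for every edge $a$ outside $F$. By~\eqref{eq:mu}, the sum of $w'(a)$ over the links $a$ of $G$ that are incident with $v$ and lie outside $F$ is at most $\mu(v)$.

By Lemma~\ref{lem:contract}, the entries of the new crossing matrix are $A(\hat a,\hat b)$, where $A=A_\D$. Here $\hat a=\{a\}+P_u+P_v$ for a link $a=uv$ of $G$, and $\hat a=\{a\}$ for a loop of $G$. Expand $A(\hat a,\hat b)$ by bilinearity, and bound the sum modulo $2$ by the sum of the integers. This gives
\begin{equation}\label{eq:expand}
\Phi(\D/F)\le\Phi(\D)+2\sum_{a,v}w(a)\mu(v)A(a,P_v)+\sum_{u,v}\mu(u)\mu(v)A(P_u,P_v).
\end{equation}

Put $\lambda(e)=0$ for loops and outer links, so that $\E\,\lambda(e)\le Qw(e)$ for every edge $e$. The middle term of~\eqref{eq:expand} is at most $2\sum_{a,e}w(a)A(a,e)\lambda(e)$. Its expectation is at most $2Q\,\Phi(\D)$.

In the last term, the pairs $u,v$ from different clusters contribute at most
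\[
\sum_{e,f}A(e,f)\lambda(e)\lambda(f),
\]
where the sum is over ordered pairs of inner links from different clusters. By independence, each such pair contributes at most $Q^2A(e,f)$ in expectation. The pairs $u,v$ from one cluster $U$ contribute at most $4Q^2k_U$ in expectation, by Proposition~\ref{prop:tree}. The odd pairs of $H_U$ contribute $2k_U$ to $\Phi(\D)$. So the last term has expectation at most $2Q^2\Phi(\D)$.

Altogether $\E\,\Phi(\D/F)\le(1+2Q+2Q^2)\Phi(\D)\le5Q^2\Phi(\D)$, and some choice of $F$ satisfies this bound.
\end{proof}

\subsection{Putting the rounds together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\D$ be a drawing of $G$ on $S$ with $k$ odd pairs. Call an edge \emph{even} if it belongs to no odd pair. First contract a maximal forest of even edges, rooted arbitrarily. By Lemma~\ref{lem:contract}, the crossing matrix of the remaining edges does not change. By maximality, all remaining even edges are loops. We obtain a drawing $\D_0$ with at most $2k$ links and with $\Phi(\D_0)\le2k$.

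Set
\[
n=2k+21,\qquad L=\ln n,\qquad \rho=\exp\bigl(\sqrt{L\ln L}\bigr),\qquad \Lambda=3L,\qquad \varepsilon=\frac1{\rho\Lambda}.
\]
Since $L\ge3$, we have
\[
1+\ln(2n/\varepsilon)=1+\ln 6+L+\ln L+\sqrt{L\ln L}\le\Lambda ,
\]
as required. By~\eqref{eq:Q}, $Q=O(L^3)$. Here and below the implicit constants depend only on $S$.

Apply Lemma~\ref{lem:oneround} as long as there are links. Each round divides the number of links by at least $1/(\varepsilon\Lambda)=\rho$. Since $2k<n=e^L$, no link is left after at most $t=\lceil\sqrt{L/\ln L}\,\rceil$ rounds. At that point all weights equal $\varepsilon$, so the number $k^*$ of odd pairs satisfies
\[
k^*\le\frac{(5Q^2)^t\,\Phi(\D_0)}{2\varepsilon^2}\le k\,(5Q^2)^t\rho^2\Lambda^2=k\cdot\exp\bigl(O(\sqrt{L\ln L})\bigr).
\]

Every component of $G$ has now been contracted to a vertex. If there are several vertices, join them by a tree of auxiliary edges, drawn arbitrarily, and contract this tree too. All other edges are loops, so by Lemma~\ref{lem:contract} their crossing matrix does not change. We have reached a drawing on $S$ with one vertex and $k^*$ odd pairs.

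By Proposition~\ref{prop:onevertex}, we can redraw it with the same rotation and with at most $c_gk^*$ crossings. Undo the contractions in reverse order using part~2) of Lemma~\ref{lem:contract}, and delete the auxiliary edges. The result is a drawing of $G$ on $S$ with at most $c_gk^*$ crossings. The contracted edges of $G$ form a spanning tree in each component, and none of them is crossed. Finally, $L\ln L=O(\ln k\,\ln\ln k)$ for $k\ge3$, which gives the stated bound.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} leaves open whether $\crs(G)=O(\ocr(G))$, and the same question for $\pcr(G)$. Our loss comes from multiplying a polylogarithmic factor over many rounds. A bound of the form $k\log^{O(1)}k$ would be a natural next step. The question whether $\pcr(G)=\crs(G)$ for all graphs is not touched by our method.

The \emph{independent odd crossing number} counts only the odd pairs of nonadjacent edges. In terms of the crossing matrix, the entries of adjacent pairs are then free, as in the minimum rank problem of Fulek and Kyn\v{c}l~\cite{FK19}. For simple graphs of maximum degree $3$ this makes no difference. Indeed, any two edges at a vertex are consecutive in its rotation, and swapping them there changes only their own crossing parity. So Theorem~\ref{thm:main} holds for these graphs with the independent odd crossing number in place of $\ocr_S$. For general graphs in the plane, a quadratic bound is known~\cite{PSS10}. We ask whether the exponent $1+o(1)$ can be reached there as well.

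\begin{thebibliography}{99}

\bibitem{AKPW} N. Alon, R. M. Karp, D. Peleg and D. West, A graph-theoretic game and its application to the $k$-server problem, \emph{SIAM J. Comput.} 24 (1995).

\bibitem{BLR10} P. Biswal, J. R. Lee and S. Rao, Eigenvalue bounds, spectral partitioning, and metrical deformations via flows, \emph{J. ACM} 57 (2010).

\bibitem{Bo94} A. Bouchet, Circle graph obstructions, \emph{J. Combin. Theory Ser. B} 60 (1994).

\bibitem{CN00} G. Cairns and Y. Nikolayevsky, Bounds for generalized thrackles, \emph{Discrete Comput. Geom.} 23 (2000).

\bibitem{CT22} J. Chuzhoy and Z. Tan, A subpolynomial approximation algorithm for graph crossing number in low-degree graphs, \emph{Proc. STOC 2022}.

\bibitem{DHJWZ} C. Dan, K. A. Hansen, H. Jiang, L. Wang and Y. Zhou, Low rank approximation of binary matrices: column subset selection and generalizations, \emph{Proc. MFCS 2018}.

\bibitem{FK18} R. Fulek and J. Kyn\v{c}l, The $\Z_2$-genus of Kuratowski minors, arXiv:1803.05085.

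\bibitem{FK19} R. Fulek and J. Kyn\v{c}l, $\Z_2$-genus of graphs and minimum rank of partial symmetric matrices, \emph{Proc. SoCG 2019}; arXiv:1903.08637.

\bibitem{GRST} G. Goranci, H. R\"acke, T. Saranurak and Z. Tan, The expander hierarchy and its applications to dynamic graph algorithms, \emph{Proc. SODA 2021}.

\bibitem{Ha34} H. Hanani (Ch. Chojnacki), \"Uber wesentlich unpl\"attbare Kurven im dreidimensionalen Raume, \emph{Fund. Math.} 23 (1934).

\bibitem{KT21} J. Karl and G. T\'oth, A slightly better bound on the crossing number in terms of the pair-crossing number, preprint, 2021.

\bibitem{KM04} P. Kolman and J. Matou\v{s}ek, Crossing number, pair-crossing number, and expansion, \emph{J. Combin. Theory Ser. B} 92 (2004).

\bibitem{LR99} T. Leighton and S. Rao, Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms, \emph{J. ACM} 46 (1999).

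\bibitem{Ma14} J. Matou\v{s}ek, Near-optimal separators in string graphs, \emph{Combin. Probab. Comput.} 23 (2014).

\bibitem{MT01} B. Mohar and C. Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.

\bibitem{PT00} J. Pach and G. T\'oth, Which crossing number is it anyway?, \emph{J. Combin. Theory Ser. B} 80 (2000).

\bibitem{PSS07} M. J. Pelsmajer, M. Schaefer and D. \v{S}tefankovi\v{c}, Removing even crossings, \emph{J. Combin. Theory Ser. B} 97 (2007).

\bibitem{PSS08} M. J. Pelsmajer, M. Schaefer and D. \v{S}tefankovi\v{c}, Odd crossing number and crossing number are not the same, \emph{Discrete Comput. Geom.} 39 (2008).

\bibitem{PSS09} M. J. Pelsmajer, M. Schaefer and D. \v{S}tefankovi\v{c}, Removing even crossings on surfaces, \emph{European J. Combin.} 30 (2009).

\bibitem{PSS10} M. J. Pelsmajer, M. Schaefer and D. \v{S}tefankovi\v{c}, Removing independently even crossings, \emph{SIAM J. Discrete Math.} 24 (2010).

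\bibitem{Ra08} H. R\"acke, Optimal hierarchical decompositions for congestion minimization in networks, \emph{Proc. STOC 2008}.

\bibitem{Sch} M. Schaefer, The graph crossing number and its variants: a survey, \emph{Electron. J. Combin.}, Dynamic Survey DS21.

\bibitem{So25} O. Sol\'e Pi, Pair crossing number, cutwidth, and good drawings on arbitrary point sets, \emph{Discrete Comput. Geom.} (2025).

\bibitem{To08} G. T\'oth, Note on the pair-crossing number and the odd-crossing number, \emph{Discrete Comput. Geom.} 39 (2008).

\bibitem{To13} G. T\'oth, A better bound for the pair-crossing number, in \emph{Thirty Essays on Geometric Graph Theory}, Springer, 2013.

\bibitem{Tu70} W. T. Tutte, Toward a theory of crossing numbers, \emph{J. Combin. Theory} 8 (1970).

\bibitem{Va05} P. Valtr, On the pair-crossing number, in \emph{Combinatorial and Computational Geometry}, MSRI Publ. 52, 2005.

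\bibitem{Wi96} D. B. Wilson, Generating random spanning trees more quickly than the cover time, \emph{Proc. STOC 1996}.

\end{thebibliography}

\end{document}
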